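\documentclass{amsart}
\usepackage{amssymb}
\usepackage{slashed}

\newcommand{\abs}[1]{\left\vert #1 \right\vert}
\newcommand{\norm}[1]{\left\Vert #1 \right\Vert}
\newcommand{\ang}[1]{\langle #1 \rangle}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Proj}{\mathbf{P}}
\newcommand{\Sch}{\mathfrak{S}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\sA}{\slashed{A}}
\newcommand{\sE}{\slashed{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ext}{\mathrm{ext}}
\newcommand{\vac}{\mathrm{vac}}
\newcommand{\kin}{\mathrm{kin}}
\newcommand{\df}{\mathrm{df}}
\newcommand{\cf}{\mathrm{cf}}
\newcommand{\ev}{\mathrm{e}}
\newcommand{\od}{\mathrm{o}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
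\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Det}{det}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]

\title[2d Maxwell-Dirac with a Dirac sea]{Global well-posedness of the 2d Maxwell-Dirac system with a filled Dirac sea}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the Maxwell-Dirac system in two space dimensions in the form proposed by Dirac and Heisenberg: the negative energy states are occupied, and the electromagnetic field is driven by the renormalized current of infinitely many fermions. For positive mass and every coupling constant, we prove global well-posedness in the energy space, with no ultraviolet cutoff and no assumption of smallness or symmetry. In contrast to the system for a single spinor, the conserved energy is nonnegative, so the field energy and the number of particles stay bounded for all time. Smooth external currents acting on the vacuum produce globally smooth fields. The proof combines an $L^2$ bilinear null form estimate for operator kernels with a normal form transformation.
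\end{abstract}

\maketitle

\section{Introduction}\label{A}

The subject of this paper is the Cauchy problem on $\R^{1+2}$ for the system
\begin{gather}
  \label{Dirac}
  i\partial_t \gamma = [H_A + \phi,\gamma], \qquad H_A = \sigma\cdot(D-A) + \sigma_3,
  \\
  \label{Maxwell}
  \partial_t E = \curl B - g(J+J_\ext), \qquad \dv E = g(\rho+\rho_\ext).
\end{gather}
Here $D=-i\nabla$, the $\sigma_k$ are the Pauli matrices and $\sigma=(\sigma_1,\sigma_2)$. The potentials $\phi$ and $A=(A_1,A_2)$ are real, and
$$
  E = -\partial_t A - \nabla\phi, \qquad B = \curl A = \partial_1A_2-\partial_2A_1, \qquad \curl B = (\partial_2B,-\partial_1B).
$$
The mass has been scaled to one, the coupling constant $g>0$ is arbitrary, and $(\rho_\ext,J_\ext)$ is a given external source, possibly zero. The unknown $\gamma$ is an operator on $L^2(\R^2;\C^2)$ obeying the Pauli principle $0\le\gamma\le1$. It is a perturbation of the \emph{Dirac sea} $P_0$, the negative spectral projection of $H_0$.

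The kernel of such an operator is singular on the diagonal, so its charge $\rho$ and current $J$ are defined by point splitting. Fix a real, even $\chi\in C_c^\infty(\R)$ equal to one near the origin. For $a \in \mathcal S(\R^2)$, let $a_\eps$ be the Weyl quantization of $a(x)\chi(2\eps\abs{p})$. For a bounded operator $X$ define distributions $\rho_\eps[X]$ and $j_\eps[X]$ by
$$
  \ang{\rho_\eps[X],a} = \Tr(a_\eps X), \qquad \ang{j_\eps[X],a} = \Tr(\sigma a_\eps X).
$$
Then
\begin{equation}\label{Ren}
  \rho = \lim_{\eps\to0}\rho_\eps[\gamma-\tfrac12],
  \qquad
  J = \lim_{\eps\to0}\left( j_\eps[\gamma-\tfrac12] - \frac{c_\chi}{\eps}A \right),
  \qquad c_\chi = \frac1{8\pi}\int_0^\infty\chi(s)\,ds.
\end{equation}
We shall see that these limits are gauge invariant and independent of $\chi$. Thus no cutoff remains in the equations.

If one takes instead $\gamma$ of rank one, generated by a spinor $\psi$, and sets $\rho=\abs{\psi}^2$ and $J=\psi^*\sigma\psi$, the result is the classical Maxwell-Dirac system. That system was the motivation for the bilinear estimates of Selberg \cite{Sel}, and D'Ancona and Selberg \cite{DS} went on to prove its global well-posedness in 2d. Its energy has no sign \cite{GS}, so their argument relies on the conservation of charge, and gives bounds which grow rapidly with time.

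Filling the negative energy states is the physical remedy for this defect, and it leads to \eqref{Dirac}--\eqref{Ren}. Equations of this type go back to Dirac \cite{Dir} and Heisenberg \cite{Hei}. They describe the back-reaction of pair creation and vacuum polarization on the field; see \cite{KE} for numerical work in a spatially homogeneous setting. The mathematical theory of the nonlinear problem has mostly concerned regularized models. Hainzl, Lewin and Sparber \cite{HLSp} proved global existence in 3d with an ultraviolet cutoff, the Maxwell field being replaced by the instantaneous Coulomb interaction; see \cite{BM} for a 2d model of the same kind. Gravejat, Hainzl, Lewin and S\'er\'e \cite{GHLS} included the magnetic field in the static 3d problem, for small sources and with a Pauli-Villars regularization. Without a cutoff, the evolution of the sea in a prescribed field is well understood \cite{Rui,LM,DDMS}, whereas well-posedness of a coupled model of semiclassical electrodynamics is stated as a conjecture in \cite{JKMS}.

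We prove that the coupled system in 2d is globally well-posed for all data in the energy space. To our knowledge this is the first global existence theorem, without cutoff or symmetry, for a Dirac sea coupled to the Maxwell field in more than one space dimension. Our method needs a nonzero mass. It also needs $E\in L^2$, which in 2d means that the total charge, external charges included, is zero.

There are three difficulties. First, $\gamma-P_0$ is in general not Hilbert-Schmidt. As in the external field problem \cite{Rui,LM,DDMS}, one must compare $\gamma$ with a projection which moves with the field, and we use the negative spectral projection $P_A$ of $H_A$. Second, the energy of $Q=\gamma-P_A$ does not control the current at a fixed time. It does control the current in $L^2$ of space-time, by a null form estimate in the spirit of \cite{KM,Sel} which holds exactly at the regularity we need. Third, the source term in the equation for $Q$ is not Hilbert-Schmidt, even for smooth fields. Its leading part can be removed by a normal form in the sense of Shatah \cite{Sha}, since a free photon cannot create a massive pair. The denominators degenerate at high frequency, but the same null structure makes the normal form bounded on the energy space.

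We now fix notation. The $L^2$ norm of a function is $\norm{\cdot}$, the norm of the Schatten class $\Sch_r$ is $\norm{\cdot}_r$, and $\norm{\cdot}_\infty$ is the operator norm. For matrices we use the trace $\tr$ and the Hilbert-Schmidt norm $\abs{\cdot}$. We write $\slashed a=\sigma\cdot a$, $\ang{p}=(1+\abs{p}^2)^{1/2}$ and $\Lambda=\ang{D}$. The Fourier projections onto $\abs{\xi}\le1$ and $\abs{\xi}>1$ are $\Proj_{\le1}$ and $\Proj_{>1}$, and $E=E^\df+E^\cf$ is the splitting into divergence-free and curl-free parts. A map between Banach spaces is called \emph{regular} if it is $C^\infty$ and if the map and each of its derivatives are bounded on bounded sets.

The Fourier transform is unitary, and $\widehat X(p,q)$ is the kernel of $X$ on the Fourier side. Throughout,
$$
  \xi=p-q, \qquad \Omega=\ang{p}+\ang{q}.
$$
Multiplication by $a$ has the kernel $(2\pi)^{-1}\widehat a(\xi)$, and for $a_\eps$ this is multiplied by $\chi(\eps\abs{p+q})$. Whenever the integrals converge absolutely we define
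\begin{equation}\label{Dens}
  \widehat{\rho[X]}(\xi) = \frac1{2\pi}\int\tr\widehat X(p,p-\xi)\,dp,
  \qquad
  \widehat{j[X]}(\xi) = \frac1{2\pi}\int\tr\bigl(\sigma\widehat X(p,p-\xi)\bigr)\,dp.
\end{equation}
Inserting $\chi(\eps\abs{p+q})$ gives $\rho_\eps[X]$ and $j_\eps[X]$. By dominated convergence these tend to $\rho[X]$ and $j[X]$ in $L^2$ if
$$
  \norm{X}_\cT := \Bigl\Vert \int\bigl\vert\widehat X(p,p-\xi)\bigr\vert\,dp \Bigr\Vert_{L^2_\xi}<\infty.
$$
Two simple facts will be used repeatedly.

\begin{lemma}\label{A:Lemma1}
Let $s,s'\ge0$ and $s+s'>1$. Then
$$
  \norm{X}_\cT\lesssim\Vert\Lambda^sX\Lambda^{s'}\Vert_2,
  \qquad
  \norm{X}_\cT\lesssim\Vert\Lambda^{1/2}X\Lambda^{1/2}\Vert_1.
$$
\end{lemma}

\begin{proof}
By H\"older's inequality, $\int\ang{p}^{-2s}\ang{p-\xi}^{-2s'}dp\le\int\ang{p}^{-2s-2s'}dp$, so the first bound follows from the Cauchy-Schwarz inequality. The second reduces to operators of rank one, where it is the product estimate $H^{1/2}\cdot H^{1/2}\subset L^2$.
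\end{proof}

\begin{lemma}\label{A:Lemma2}
Let $V\in H^1$ and $a\in\mathcal S$. Then $\norm{[V,a_\eps]}_2\le C_a\norm{\nabla V}$, and $[V,a_\eps]\to0$ weakly in $\Sch_2$ as $\eps\to0$.
\end{lemma}

\begin{proof}
The kernel is a constant times
$$
  \int\widehat V(k)\,\widehat a(\xi-k)\bigl[\chi(\eps\abs{p+q-k})-\chi(\eps\abs{p+q+k})\bigr]\,dk,
$$
which tends to zero pointwise. Since the dimension is two, the $L^2$ norm of the bracket with respect to $p+q$ is $O(\abs{k})$ uniformly in $\eps$. The inequalities of Minkowski and Young give the bound, and the weak convergence follows.
\end{proof}

\section{Main results}\label{B}

For $A\in H^1$, the operator $H_A$ is self-adjoint with domain $H^1$. Moreover $\abs{H_A}\ge1$, because $\sigma_3$ anticommutes with $\sigma\cdot(D-A)$. Let $P_A$ be its negative spectral projection and $S_A=1-2P_A$. Setting $Q=\gamma-P_A$ and $\Gamma=\gamma-\gamma^2$, we have
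\begin{equation}\label{Pauli}
  G:=(1-P_A)\gamma(1-P_A)+P_A(1-\gamma)P_A=\tfrac12(S_AQ+QS_A)=Q^2+\Gamma.
\end{equation}
Thus $\Tr G$ counts the particles above the sea together with the holes in it. Their energy is
\begin{equation}\label{Kin}
  \cE_\kin=\Tr\bigl(\abs{H_A}^{1/2}G\abs{H_A}^{1/2}\bigr)\sim\norm{Q}_\cH^2+\norm{\Gamma}_{\cH_1},
\end{equation}
where the implicit constants depend on $\norm{A}_{H^1}$ (see section \ref{D}) and
$$
  \norm{Q}_\cH^2=\Vert\Lambda^{1/2}Q\Vert_2^2+\Vert Q\Lambda^{1/2}\Vert_2^2=\iint\Omega\,\vert\widehat Q\vert^2\,dp\,dq,
  \qquad
  \norm{\Gamma}_{\cH_1}=\Vert\Lambda^{1/2}\Gamma\Lambda^{1/2}\Vert_1.
$$
The total energy is
$$
  \cE=\frac1{2g}\left(\norm{E}^2+\norm{B}^2\right)+\cE_\kin+\cE_\vac(A),
$$
where $\cE_\vac(A)\ge0$ is the energy of the polarized sea, defined in \eqref{Evac} below.

We use the Coulomb gauge at high frequency and the temporal gauge at low frequency:
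\begin{equation}\label{Gauge}
  \Proj_{>1}\dv A=0,\qquad\Proj_{\le1}\phi=0.
\end{equation}
Let $\cD$ be the real Banach space of all
$$
  (A,E,Q,\Gamma)\in H^1\times L^2\times\cH\times\cH_1
$$
with $A,E$ real, $Q,\Gamma$ self-adjoint and $\Proj_{>1}\dv A=0$. A \emph{state} is a triple $(A,E,\gamma)$ with $0\le\gamma\le1$ and $(A,E,\gamma-P_A,\gamma-\gamma^2)\in\cD$. Distances between states are measured in $\cD$. We show at the end of this section that every state has a charge density $\rho\in H^{-1/2}$. Currents are measured in the norm
$$
  \norm{J}_\cY^2=\Vert J^\df\Vert^2+\Vert J^\cf\Vert_{H^{-1/2}}^2.
$$

\begin{theorem}\label{Main}
Let $g>0$, and let $(\rho_\ext,J_\ext)\in C(\R;H^{-1/2}\times L^2)$ satisfy $\partial_t\rho_\ext+\dv J_\ext=0$. Let $(A^0,E^0,\gamma^0)$ be a state which satisfies the Gauss law in \eqref{Maxwell} at $t=0$. Then \eqref{Dirac}--\eqref{Ren} has a unique solution with these data, in the gauge \eqref{Gauge}, such that
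\begin{equation}\label{Class}
  (A,E,Q,\Gamma)\in C(\R;\cD),\qquad\phi\in C(\R;H^{3/2}),\qquad J\in L^2_{\mathrm{loc}}(\R;\cY).
\end{equation}
The solution does not depend on $\chi$. On compact time intervals it is a locally Lipschitz function of the data and the source, and
\begin{equation}\label{Energy}
  \cE(t)=\cE(0)-\int_0^t\!\!\int E\cdot J_\ext\,dx\,ds.
\end{equation}
In particular, if $J_\ext=0$, then for all $t\in\R$,
\begin{equation}\label{Uniform}
  \frac1{2g}\left(\norm{E(t)}^2+\norm{B(t)}^2\right)+\Tr G(t)\le\cE(0).
\end{equation}
\end{theorem}

Here \eqref{Dirac} is understood in the sense of quadratic forms on $H^1$, integrated in time, and the limit defining $J$ is taken in distributions on $\R^{1+2}$. The proof occupies sections \ref{E} and \ref{F}. Note that \eqref{Uniform} gives the Lyapunov stability of the vacuum $(0,0,P_0)$, in terms of gauge invariant quantities, for every $g$.

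For example, with no external source one can take $A^0=0$, $\gamma^0=P_0$ and any divergence-free $E^0\in L^2$. This is a pulse of light of arbitrary strength in the vacuum. One can also add finitely many electrons and equally many holes with Schwartz wave functions, together with their Coulomb field.

\subsection{Global regularity}

The solutions do not lose smoothness.

\begin{theorem}\label{Reg}
Consider the solution in Theorem \ref{Main}.
\begin{enumerate}
\item Suppose that the data are $(0,0,P_0)$, and that the source vanishes for $t\le0$ and belongs to $C^\infty(\R;H^k)$ for all $k$. Then $\phi,A,\rho,J\in C^\infty(\R;H^k)$ for all $k$.
\item Suppose that the translates by $y\in\R^2$ of the data and the source are $C^k$ functions of $y$, in the topologies of Theorem \ref{Main}. Then the same holds for the solution. In particular, $E,B\in C(\R;H^k)$.
\end{enumerate}
\end{theorem}

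This is proved in section \ref{F}. We turn to the estimates behind these two theorems.

\subsection{A null form estimate}

Let $\Pi_\pm(p)=\frac12\bigl(1\pm\ang{p}^{-1}(\slashed p+\sigma_3)\bigr)$ be the symbols of $\Pi_+=1-P_0$ and $\Pi_-=P_0$. We split operators into even and odd parts,
$$
  X_\ev=\Pi_+X\Pi_++\Pi_-X\Pi_-,\qquad X_\od=\Pi_+X\Pi_-+\Pi_-X\Pi_+.
$$
Under the free evolution, the odd part oscillates with the frequencies $\pm\Omega$. For fixed $\xi$, the level sets of $\Omega$ are ellipses, which arise by intersecting one sheet of the mass hyperboloid with a translate of the other. They take the place of the intersections of cones in \cite{Sel}.

When $\xi\neq0$ is fixed, we take the components of vectors, and of $\sigma$, in the positively oriented orthonormal frame in which $\xi=(\abs{\xi},0)$. The index $1$ then refers to curl-free parts and the index $2$ to divergence-free parts. Set
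$$
  w^\pm_{kl}=\tr\bigl(\sigma_k\Pi_\pm(p)\sigma_l\Pi_\mp(q)\bigr),
  \qquad
  M=(\Omega^2-\abs{\xi}^2)^{1/2},\qquad\beta=(1-4M^{-2})^{1/2}.
$$
Note that $w^\pm_{kk}=\abs{\Pi_\pm(p)\sigma_k\Pi_\mp(q)}^2$. The following is the usual two-body phase space computation, which we carry out in section \ref{H}.

\begin{lemma}\label{Ellipse}
Fix $\xi\neq0$. There are coordinates $(M,\theta)\in(2,\infty)\times[0,2\pi)$ for $p\neq\xi/2$ in which $dp=\Omega^{-1}\ang{p}\ang{q}\,dM\,d\theta$ and
\begin{align*}
  w^\pm_{11}\,dp&=\tfrac14\Omega\,(1-\beta^2\cos^2\theta)\,dM\,d\theta,
  \\
  w^\pm_{22}\,dp&=\tfrac14M^2\Omega^{-1}(1-\beta^2\sin^2\theta)\,dM\,d\theta,
  \\
  w^\pm_{12}\,dp=\overline{w^\pm_{21}}\,dp&=-\tfrac14(M\beta^2\sin\theta\cos\theta\pm2i)\,dM\,d\theta.
\end{align*}
Moreover, $-\abs{\xi}^2\le M^2-\abs{p+q}^2\le4$, and
\begin{equation}\label{Ward}
  \Pi_\mp(q)\Pi_\pm(p)=\pm\abs{\xi}\Omega^{-1}\,\Pi_\mp(q)\sigma_1\Pi_\pm(p).
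\end{equation}
\end{lemma}

We drop the sign from $w_{kk}^\pm$. Since $M^2=2(1+\ang{p}\ang{q}+p\cdot q)$, the factor $M^2$ in $w_{22}$ is small compared with $\Omega^2$ when $p$ and $-q$ are large and nearly parallel. This is the null structure.

By a \emph{cutoff sequence} we mean a uniformly bounded sequence of scalar functions $m_n(p,q)$ which tends to $1$ pointwise and satisfies $\sup_\xi\int\abs{m_n(p,p-\xi)}^2dp<\infty$ for each $n$. An example is $\chi(\eps_n\abs{p+q})$ with $\eps_n\to0$. We write $m_nX$ for the operator with kernel $m_n\widehat X$. It belongs to $\cT$ if $X\in\Sch_2$.

\begin{theorem}\label{Null}
For $X\in\cH$, the integral defining $\rho[X_\od]$ converges absolutely for almost every $\xi$, we have $\rho_\eps[X_\od]\to\rho[X_\od]$ in $H^{-1/2}$, and
\begin{equation}\label{Null1}
  \norm{\rho[X_\od]}_{H^{-1/2}}\lesssim\norm{X}_\cH.
\end{equation}
Suppose further that $Z\in C([0,T];\cH)$ solves $\partial_tZ+i[H_0,Z]=F$, where $F\in L^1(0,T;\cH)$. Then for every cutoff sequence, $j[m_nZ_\od]$ converges in $L^2(0,T;\cY)$. The limit $j[Z_\od]$ is independent of the sequence, and, uniformly in $T$,
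\begin{equation}\label{Null2}
  \norm{j[Z_\od]}_{L^2\cY}\lesssim\norm{Z(0)}_\cH+\norm{F}_{L^1\cH}.
\end{equation}
\end{theorem}

See section \ref{C} for the proof. For $Z$ of rank one, \eqref{Null2} is a bilinear estimate of Klainerman-Machedon type. That such estimates extend to Hilbert-Schmidt kernels has been used for nonrelativistic fermions in \cite{CHP}.

\subsection{A normal form}

Put $R_A=(H_A+i\omega)^{-1}$ for $\omega\in\R$. The derivative of $A\mapsto P_A$ in the direction $E\in L^2$ is
\begin{equation}\label{Pprime}
  P_A'[E]=-\frac1{2\pi}\int_\R R_A\sE R_A\,d\omega.
\end{equation}
The integral converges as a quadratic form on $H^1$, since $\norm{R_Af}_{H^1}\lesssim\ang{\omega}^{-1}\norm{f}_{H^1}$. This will be the source term in the equation for $Q$. For $A=0$, a residue calculation gives
\begin{equation}\label{Pzero}
  \widehat{P_0'[E]}(p,q)=\frac1{2\pi\Omega}\sum_\pm\Pi_\pm(p)\,\sigma\cdot\widehat E(\xi)\,\Pi_\mp(q),
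\end{equation}
which fails to be square integrable. To remove it, define an odd operator $N=N(E,B)$ by
$$
  \widehat N=\frac1{2\pi\Omega}\sum_\pm\Pi_\pm(p)\,\sigma\cdot n^\pm\,\Pi_\mp(q),
  \qquad
  n^\pm=\mp\frac{i\widehat E^{\cf}(\xi)}{\Omega}+\frac{\widehat{\curl B}(\xi)\mp i\Omega\widehat E^{\df}(\xi)}{M^2}.
$$
It is self-adjoint when $E$ and $B$ are real.

\begin{theorem}\label{Normal}
For $(E,B)\in\cY\times L^2$, the integral defining $j[N]$ converges absolutely for almost every $\xi$, we have $j[m_nN]\to j[N]$ in $\cY$ for every cutoff sequence, and
$$
  \norm{N}_\cH+\norm{j[N]}_\cY+\sup_n\norm{j[m_nN]}_\cY\lesssim\norm{E}_\cY+\norm{B}.
$$
If $\partial_tE=\curl B-I$ and $\partial_tB=-\curl E$, with $I\in L^1\cY$, then, as an identity between kernels,
\begin{equation}\label{Homol}
  \partial_tN(E,B)+i[H_0,N(E,B)]=P_0'[E]-N(I,0).
\end{equation}
\end{theorem}

This is also proved in section \ref{C}.

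\subsection{The polarized vacuum}

In this subsection $A\in H^1$ is real, and no gauge condition is imposed. With $\Det_4$ denoting the regularized determinant \cite[Chapter 9]{Sim}, define
\begin{equation}\label{Evac}
  \cE_\vac(A)=\frac12\int\kappa(\xi)\vert\widehat B(\xi)\vert^2\,d\xi-\frac1{2\pi}\int_\R\log\abs{\Det_4(1-\sA R_0)}\,d\omega,
\end{equation}
where
$$
  \kappa(\xi)=\frac1{8\pi}\int_2^\infty\frac{1+4M^{-2}}{M^2+\abs{\xi}^2}\,dM\sim\ang{\xi}^{-1}
$$
is the familiar one-loop polarization function. Formula \eqref{Evac} is the renormalized version of $\frac12\Tr(\abs{H_0}-\abs{H_A})$.

\begin{theorem}\label{Vac}
\leavevmode
\begin{enumerate}
\item The map $A\mapsto\Lambda^{3/4}(P_A-P_0)$ is regular from $H^1$ to the bounded operators. The map $A\mapsto P_A'-P_0'$ is regular from $H^1$ to the bounded linear maps $L^2\to\cH$.
\item For $\gamma=P_A$, the two limits in \eqref{Ren} exist in $L^2$ and $H^{-1}$ respectively, with bounds which are uniform for $0<\eps\le1$ and $A$ in a bounded set. The limits $\rho_\vac(A)$ and $J_\vac(A)$ are independent of $\chi$, and are regular maps $H^1\to L^2$.
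\item The partial trace of $P_A-\frac12$ over $\C^2$ is Hilbert-Schmidt.
\item $\cE_\vac$ is $C^1$ on $H^1$, with $d\cE_\vac(A)[a]=-\int J_\vac(A)\cdot a\,dx$. Moreover, $\dv J_\vac(A)=0$.
\end{enumerate}
\end{theorem}

The proof, in section \ref{D}, uses a resolvent expansion and Furry's charge conjugation argument, as in \cite{HLSe,GHLS}. The large data theory depends also on a sign.

\begin{theorem}\label{Pos}
$\cE_\vac(A)\ge0$ for all real $A\in H^1$.
\end{theorem}

In substance this is the diamagnetic inequality for fermion determinants, which goes back to the lattice estimates of Brydges, Fr\"ohlich and Seiler \cite{BFS}; see also \cite{Fry}. We need it for the specific functional \eqref{Evac}, so in section \ref{G} we give a direct proof, by a continuum version of the transfer matrix argument.

Finally, we show how these results combine. Since $Q_\ev=\frac12S_0(S_0Q+QS_0)$ and $S_0=S_A+2(P_A-P_0)$, identity \eqref{Pauli} gives, for every state,
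\begin{equation}\label{Even}
  Q_\ev=\Theta(A,Q,\Gamma):=S_0\bigl(Q^2+\Gamma+(P_A-P_0)Q+Q(P_A-P_0)\bigr).
\end{equation}
By Lemma \ref{A:Lemma1} and Theorem \ref{Vac}(1), $\Theta$ is a regular map from $H^1\times\cH\times\cH_1$ to $\cT$. Hence the first limit in \eqref{Ren} exists in $H^{-1/2}$ and equals
\begin{equation}\label{rho}
  \rho=\rho_\vac(A)+\rho[\Theta(A,Q,\Gamma)]+\rho[Q_\od].
\end{equation}
Suppose in addition that $(A,Q,\Gamma)$ depends continuously on $t$ and that $Q=N(E,B)+Z$, with $(E,B)\in C([0,T];\cY\times L^2)$ and $Z$ as in Theorem \ref{Null}. Then the second limit exists in $L^2(0,T;H^{-1})$ and equals
\begin{equation}\label{J}
  J=J_\vac(A)+j[Q],\qquad j[Q]:=j[\Theta(A,Q,\Gamma)]+j[N(E,B)]+j[Z_\od]\in L^2\cY.
\end{equation}

\section{Proof of the null form and normal form estimates}\label{C}

We fix $\xi$, and we use repeatedly that $\int_2^\infty\Omega^{-2}\,dM\lesssim\ang{\xi}^{-1}$.

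\subsection{Proof of Theorem \ref{Null}}

Let $Y(p,q)$ be the kernel of $\Pi_\pm X\Pi_\mp$. Then $\abs{\tr(\sigma_kY)}\le w_{kk}^{1/2}\abs{Y}$, and \eqref{Ward} gives $\abs{\tr Y}\le\abs{\xi}\Omega^{-1}w_{11}^{1/2}\abs{Y}$. By Lemma \ref{Ellipse},
$$
  \left(\int\abs{\tr Y}\,dp\right)^2
  \le\int\frac{\abs{\xi}^2w_{11}}{\Omega^3}\,dp\int\Omega\abs{Y}^2dp
  \lesssim\ang{\xi}\int\Omega\abs{Y}^2dp.
$$
This proves \eqref{Null1} and, by dominated convergence, the statement about $\rho_\eps$.

Next let $Z(t)=e^{-itH_0}Xe^{itH_0}$, so that $\Pi_\pm Z\Pi_\mp$ has the kernel $e^{\mp it\Omega}Y$. Let $m$ be a member of a cutoff sequence, or a difference of two such functions. Plancherel's theorem in $t$ and the Cauchy-Schwarz inequality on each ellipse give
$$
  \int_\R\abs{\int e^{\mp it\Omega}\,m\tr(\sigma_kY)\,dp}^2dt\lesssim C_k(\xi)\int\Omega\abs{mY}^2dp,
$$
where
$$
  C_k(\xi)=\sup_{\tau>0}\frac1\tau\int w_{kk}\,\delta(\tau-\Omega)\,dp.
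$$
Since $dM=\Omega M^{-1}d\Omega$ and $M\ge2$, Lemma \ref{Ellipse} yields
$$
  C_2(\xi)\lesssim\sup\frac M\Omega\le1,\qquad C_1(\xi)\lesssim\sup\frac\Omega M\le\ang{\xi}.
$$
These are the weights in the definition of $\cY$. Hence $\norm{j[mZ_\od]}_{L^2(\R;\cY)}\lesssim\norm{mX}_\cH$. For the inhomogeneous equation, Duhamel's formula and Minkowski's inequality give
$$
  \norm{j[mZ_\od]}_{L^2\cY}\lesssim\norm{mZ(0)}_\cH+\norm{mF}_{L^1\cH}.
$$
Taking $m=m_n-m_{n'}$ shows that $j[m_nZ_\od]$ is a Cauchy sequence, and interlacing two sequences shows that the limits agree. Taking $m=m_n$ gives \eqref{Null2}.

\subsection{Proof of Theorem \ref{Normal}}

We have $\abs{n_1^\pm}=\Omega^{-1}\vert\widehat E_1\vert$ and $\abs{n_2^\pm}\le\Omega M^{-2}(\vert\widehat E_2\vert+\vert\widehat B\vert)$. Therefore
$$
  \int\Omega\,\vert\widehat N\vert^2dp
  \lesssim\sum_{\pm,k}\int\frac{w_{kk}\abs{n_k^\pm}^2}{\Omega}\,dp
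  \lesssim\int_2^\infty\left(\frac{\vert\widehat E_1\vert^2}{\Omega^2}+\frac{\vert\widehat E_2\vert^2+\vert\widehat B\vert^2}{M^2}\right)dM,
$$
which gives the bound in $\cH$. For the current, write
$$
  \tr(\sigma_k\widehat N)=\frac1{2\pi\Omega}\sum_{\pm,l}w^\pm_{kl}n_l^\pm.
$$
The terms of $n^\pm$ containing $E$ are odd in the sign. They therefore cancel in the sum, except against the term $\pm2i$ in $w_{12}^\pm$ and $w_{21}^\pm$. What remains satisfies
\begin{align*}
  \int\vert\tr(\sigma_2\widehat N)\vert\,dp
  &\lesssim\int_2^\infty\frac{\vert\widehat E_1\vert+\abs{\xi}\vert\widehat B\vert}{\Omega^2}\,dM
  \lesssim\ang{\xi}^{-1}\vert\widehat E_1\vert+\vert\widehat B\vert,
  \\
  \int\vert\tr(\sigma_1\widehat N)\vert\,dp
  &\lesssim\int_2^\infty\left(\frac{\vert\widehat E_2\vert}{M^2}+\frac{\abs{\xi}\vert\widehat B\vert}{M\Omega}\right)dM
  \lesssim\vert\widehat E_2\vert+\log(2+\abs{\xi})\vert\widehat B\vert.
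\end{align*}
This gives the bounds in $\cY$, and the convergence follows by domination.

On the block $\Pi_\pm(\cdot)\Pi_\mp$, the operation $i[H_0,\cdot]$ multiplies the kernel by $\pm i\Omega$. If $I=0$, then $\partial_t\widehat E=\widehat{\curl B}$ and $\partial_t\widehat{\curl B}=-\abs{\xi}^2\widehat E^\df$, whence $(\partial_t\pm i\Omega)n^\pm=\widehat E$. In view of \eqref{Pzero}, this is \eqref{Homol}. A current $I$ contributes $-N(I,0)$, by linearity.

\section{Proof of the vacuum estimates}\label{D}

This section contains the proof of Theorem \ref{Vac}. Implicit constants may depend on $\norm{A}_{H^1}$. Set $\mu=\ang{\omega}$ and $\Lambda_\omega=(\mu^2+\abs{D}^2)^{1/2}$. We use the following three bounds:
\begin{alignat}{2}
  \label{R1}
  \Vert\Lambda_\omega^{-s}a\Lambda_\omega^{-s'}\Vert_2&\lesssim\mu^{1-s-s'}\norm{a}&\qquad&(s,s'\ge0,\ s+s'>1),
  \\
  \label{R2}
  \Vert a\Lambda_\omega^{-s}\Vert_r&\lesssim\mu^{2/r-s}\norm{a}_{H^1}&&(2\le r<\infty,\ sr>2),
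  \\
  \label{R3}
  \Vert\Lambda_\omega^sR_A\Lambda_\omega^{1-s}\Vert_\infty&\lesssim1&&(0\le s\le1).
\end{alignat}
The first follows from H\"older's inequality as in Lemma \ref{A:Lemma1}. The second follows from Sobolev embedding and the Kato-Seiler-Simon inequality $\norm{a(x)b(D)}_r\lesssim\norm{a}_{L^r}\norm{b}_{L^r}$, valid for $r\ge2$ \cite[Theorem 4.1]{Sim}.

For the third, note that $\Vert\sA f\Vert\le\norm{A}_{L^4}\norm{f}_{L^4}\le\frac12\norm{\Lambda f}+C\norm{f}$. As $\abs{H_A}\ge1$, we get $\norm{\Lambda_\omega f}\sim\norm{(H_A+i\omega)f}$. Duality and interpolation give \eqref{R3}. They also give $\Vert\abs{H_A}^{1/2}f\Vert\sim\Vert\Lambda^{1/2}f\Vert$, hence \eqref{Kin}.

By the resolvent identity, each differentiation in $A$ replaces a factor $R_A$ by $R_A\slashed aR_A$. Since $\Vert\Lambda_\omega^{s-1}a\Lambda_\omega^{-s}\Vert_\infty\lesssim\norm{a}_{H^1}$, the operator in \eqref{R3} is a regular function of $A$, uniformly in $\omega$. The estimates below are products of \eqref{R1}--\eqref{R3}, so they hold for all derivatives in $A$ as well. This accounts for the assertions of regularity.

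\subsection{Proof of (1)}

We have $P_A-P_0=-\frac1{2\pi}\int R_0\sA R_A\,d\omega$. By \eqref{R2} with $r=16$,
$$
  \Vert\Lambda^{3/4}R_0\sA R_A\Vert_\infty\lesssim\mu^{-1/4}\mu^{-7/8},
$$
which is integrable. Next,
\begin{equation}\label{Diff}
  R_A\sE R_A-R_0\sE R_0=R_A\sA R_0\sE R_A+R_0\sE R_0\sA R_A.
\end{equation}
The first term on the right is $R_AY\Lambda_\omega^{1/2}R_A$, where
$$
  Y=(\sA\Lambda_\omega^{-1/4})(\Lambda_\omega R_0)(\Lambda_\omega^{-3/4}\sE\Lambda_\omega^{-1/2}),\qquad\norm{Y}_2\lesssim\mu^{-3/8}\norm{E}.
$$
The two outer factors, with $\Lambda^{1/2}$ attached at either end, contribute $\mu^{-1}$. The second term is treated in the same way after taking adjoints. So \eqref{Diff} is $O(\mu^{-11/8}\norm{E})$ in $\cH$, which is again integrable.

\subsection{Proof of (2) and (3)}

The operator $P_0-\frac12$ contributes nothing, since its symbol is traceless and the trace of the symbol against $\sigma$ is odd in $p$. Expand
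$$
  P_A-P_0=P_0'[A]+P^{(2)}+P^{(3)},\qquad P^{(k)}=-\frac1{2\pi}\int R^{(k)}\,d\omega,
$$
where
$$
  R^{(2)}=R_0\sA R_0\sA R_0,\qquad R^{(3)}=R_0\sA R_0\sA R_A\sA R_0=R^{(2)}\sA R_A=R_A\sA R^{(2)}.
$$
By \eqref{R2} with $r=4$ and $r=16$,
$$
  \Vert R^{(2)}\Vert_2\lesssim\mu^{-2},\qquad\Vert\Lambda^{3/4}R^{(3)}\Lambda^{3/4}\Vert_2\lesssim\mu^{-11/8}.
$$
Hence $P^{(2)}\in\Sch_2$, and $P^{(3)}$ is a regular function of $A$ with values in $\Sch_2\cap\cT$.

The term $P^{(2)}$ has no charge or current. Indeed, the antiunitary involution $\mathcal Cf=\sigma_1\overline f$ satisfies
\begin{equation}\label{Furry}
  \mathcal CH_0\mathcal C=-H_0,\qquad\mathcal CR_0\mathcal C=-R_0,\qquad\mathcal C\sA\mathcal C=\sA,
\end{equation}
so $\mathcal CP^{(2)}\mathcal C=-P^{(2)}$. For real $a$, the operators $a_\eps$, $\sigma_1a_\eps$ and $\sigma_2a_\eps$ are self-adjoint and commute with $\mathcal C$. Their traces against the self-adjoint operator $P^{(2)}$ are thus both real and purely imaginary.

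It remains to consider $P_0'[A]$. By \eqref{Pzero}, \eqref{Ward} and Lemma \ref{Ellipse},
$$
  \bigl\vert\tr\widehat{P_0'[A]}\bigr\vert
  =\frac{\abs{\xi}}{2\pi\Omega^2}\Bigl\vert\sum_l(w^+_{1l}-w^-_{1l})\widehat A_l\Bigr\vert
  =\frac{\vert\widehat B(\xi)\vert}{2\pi\Omega\ang{p}\ang{q}}.
$$
The coefficient of $\vert\widehat B\vert$ is bounded in $L^1_p\cap L^2_p$, uniformly in $\xi$. This proves (3) and the statements about $\rho_\vac$.

The $k$-th component of the Fourier transform of $j_\eps[P_0'[A]]$ is
$$
  \frac1{2\pi^2}\sum_l\widehat A_l(\xi)\int\chi(\eps\abs{p+q})\,\frac{\re w_{kl}^+}{\Omega}\,dp.
$$
By Lemma \ref{Ellipse}, $\Omega^{-1}\vert w_{kl}^+\vert\,dp\lesssim dM\,d\theta$. The same lemma shows that $\chi(\eps\abs{p+q})-\chi(\eps M)$ is $O(\eps\ang{\xi}^2/M)$ and vanishes unless $M\lesssim1/\eps$. So we may replace $\abs{p+q}$ by $M$, at the cost of an error $O(\eps\log(2/\eps)\ang{\xi}^2)$ in the integral. The terms with $k\neq l$ then vanish on integration in $\theta$. For $k=l=1$ the multiplier is
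$$
  \frac1{8\pi}\int_2^\infty\chi(\eps M)(1+4M^{-2})\,dM=\frac{c_\chi}{\eps}+O(\eps).
$$
For $k=l=2$ the integrand has the additional factor $1-\abs{\xi}^2/\Omega^2$, so the multiplier is $c_\chi/\eps-\abs{\xi}^2\kappa(\xi)+O(\eps\ang{\xi}^2)$. Thus the limit exists in $H^{-1}$, and
\begin{equation}\label{Jvac}
  J_\vac(A)=-\kappa(D)\curl B+j[P^{(3)}].
\end{equation}
Since $\kappa\sim\ang{\xi}^{-1}$, this is a regular map into $L^2$.

\subsection{Proof of (4)}

Let $K=\sA R_0$, which lies in $\Sch_r$ for all $r>2$. The operator $1-K=(H_A+i\omega)R_0$ is invertible. The derivative of $\log\abs{\Det_4(1-K)}$ in the direction $a\in H^1$ is
$$
  -\re\Tr\bigl(\slashed aR_0K^3(1-K)^{-1}\bigr)=-\re\Tr(\slashed aR^{(3)}),
$$
and $\Vert\slashed aR^{(3)}\Vert_1\lesssim\mu^{-2}\norm{a}_{H^1}$ by \eqref{R2}. Integrating along the segment from $0$ to $A$, we see that the last integral in \eqref{Evac} converges. The last term of \eqref{Evac} is then $C^1$, with derivative $-\Tr(\slashed aP^{(3)})=-\int a\cdot j[P^{(3)}]\,dx$. Comparison with \eqref{Jvac} gives the formula for $d\cE_\vac$.

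To prove $\dv J_\vac=0$, it suffices by continuity to show $\Tr((\sigma\cdot\nabla\zeta)R^{(3)})=0$ for Schwartz $A$ and $\zeta$. With $L=H_A+i\omega$ we have $\sigma\cdot\nabla\zeta=i[L,\zeta]$. The operator $\zeta LR^{(3)}=\zeta K^3$ is trace class, hence so is $L\zeta R^{(3)}$. Recall that $\Tr(XY)=\Tr(YX)$ for bounded $X,Y$ if both products are trace class. Using this twice,
$$
  \Tr(L\zeta R^{(3)})=\Tr(L\zeta R^{(2)}\sA R_A)=\Tr(\zeta R^{(2)}\sA)=\Tr(\zeta\sA R^{(2)})=\Tr(\zeta LR^{(3)}),
$$
as required.

\section{Proof of local well-posedness}\label{E}

We work on $[0,T]$ with $T\le1$; negative times are treated in the same way. Let $\cV$ be the space with norm $\norm{V}_{H^1}+\Vert\Lambda^{1/2}V\Vert_{L^6}$, so that $H^{3/2}\subset\cV\subset L^\infty$. By the fractional Leibniz rule,
$$
  \norm{Vf}_{H^{1/2}}\lesssim\norm{V}_{L^\infty}\norm{f}_{H^{1/2}}+\Vert\Lambda^{1/2}V\Vert_{L^4}\norm{f}_{L^4}\lesssim\norm{V}_\cV\norm{f}_{H^{1/2}}.
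$$
Hence $X\mapsto[V,X]$ has norm $O(\norm{V}_\cV)$ on both $\cH$ and $\cH_1$.

\subsection{The linear problem}\label{E1}

Suppose that $A\in CH^1\cap C^1L^2$, $\phi\in L^1H^{3/2}$ and $V=\phi-\sA\in L^1\cV$. Let $U(t)$ be the unitary propagator of $H_0+V$, given by the Dyson series, and put
$$
  \cL X=\partial_tX+i[H_0+V,X].
$$
Let $X$ be bounded and weakly continuous, and suppose that $\cL X=F$ holds when tested on functions with compactly supported Fourier transform, where $F$ is integrable in operator norm. Then $X$ satisfies the Duhamel formula relative to $H_0$, so Gronwall's inequality gives
\begin{equation}\label{Duhamel}
  U(t)^*X(t)U(t)=X(0)+\int_0^tU^*FU\,ds.
\end{equation}

With $E=-\partial_tA-\nabla\phi$ we have, as forms on $H^1$,
\begin{equation}\label{Cov}
  \cL R_A=-R_A\sE R_A,\qquad\cL P_A=-P_A'[E].
\end{equation}
Indeed, $R_A$ commutes with $H_A$, while $\partial_tR_A=R_A(\sigma\cdot\partial_tA)R_A$ and $i[\phi,R_A]=R_A(\sigma\cdot\nabla\phi)R_A$. The last identity is legitimate since multiplication by $\phi\in H^{3/2}$ preserves $H^1$. The second formula in \eqref{Cov} follows from the first by integration over $\abs{\omega}\le n$ and passage to the limit $n\to\infty$.

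\subsection{The iteration}\label{E2}

We iterate on the charge and current $u=(\rho,J)$, in the space $\cX=L^1(0,T;H^{-1/2}\times\cY)$ of real fields. For the moment no constraints are imposed. Thus the parameter $d$ consists of an arbitrary $(A^0,E^0,Q^0,\Gamma^0)\in\cD$ and an arbitrary source in $C([0,T];H^{-1/2}\times L^2)$. Given $(d,u)$, we make three definitions.

\emph{Step 1.} Put $I=g(J+J_\ext)$. Let $(E,B)\in C(\cY\times L^2)$ solve $\partial_tE=\curl B-I$ and $\partial_tB=-\curl E$, with data $(E^0,\curl A^0)$. Set
\begin{gather*}
  \phi=g\Proj_{>1}(-\Delta)^{-1}(\rho+\rho_\ext),
  \qquad
  A=A^0-\int_0^t\bigl(E^\df+\Proj_{\le1}E^\cf\bigr)\,ds,
  \\
  \widetilde E=-\partial_tA-\nabla\phi,\qquad V=\phi-\sA.
\end{gather*}
Then \eqref{Gauge} holds and $\curl A=B$. All these quantities are linear in $(d,u)$, and
\begin{equation}\label{Fields}
  \norm{E}_{L^\infty\cY}+\norm{A}_{L^\infty H^1}+\Vert\widetilde E\Vert_{L^1L^2}+\norm{V}_{L^1\cV}\lesssim\norm{d}+\norm{u}_\cX.
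\end{equation}
Only the $L^6$ bound on $\Lambda^{1/2}\Proj_{>1}A=\Lambda^{1/2}\Proj_{>1}(-\Delta)^{-1}\curl B$ goes beyond the energy inequality and Sobolev embedding. Since $(E^\df,B)$ solves a system of half-wave equations with source $I^\df\in L^1L^2$, this bound follows from Duhamel's formula and the estimate $\Vert e^{it\abs{D}}f\Vert_{L^6(\R^{1+2})}\lesssim\norm{f}_{\dot H^{1/2}}$ of Strichartz \cite{Str}.

\emph{Step 2.} Let $Z\in C\cH$ and $\Gamma\in C\cH_1$ solve
\begin{equation}\label{Zeq}
  \cL Z=-i[V,N(E,B)]+(P_A'-P_0')[\widetilde E]+N(I,0),\qquad\cL\Gamma=0,
\end{equation}
with $Z(0)=Q^0-N(E^0,\curl A^0)$ and $\Gamma(0)=\Gamma^0$. Put $Q=N(E,B)+Z$.

By \eqref{Fields} and Theorems \ref{Normal} and \ref{Vac}, the right side of the first equation is a regular function of $(d,u)$ with values in $L^1\cH$. The free evolution is a strongly continuous group of isometries on $\cH$ and on $\cH_1$. So the Dyson series for \eqref{Zeq} converge, with $n$-th terms of size $(C\norm{V}_{L^1\cV})^n/n!$. It follows that $Z,Q\in C\cH$, $\Gamma\in C\cH_1$ and $\partial_tZ+i[H_0,Z]\in L^1\cH$ are regular functions of $(d,u)$.

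\emph{Step 3.} Let $\Phi(d,u)=(\rho^\sharp,J^\sharp)$ be given by the real parts of the right sides of \eqref{rho} and \eqref{J}. By Theorems \ref{Null}--\ref{Vac}, $\Phi$ is regular with values in $CH^{-1/2}\times L^2\cY$, and the bounds are independent of $T\le1$.

The embedding of the last space into $\cX$ has norm $O(T^{1/2})$. Given $r$, we can therefore choose $T=T(r,g)$ so that, for $\norm{d}<r$, the map $\Phi(d,\cdot)$ sends the closed unit ball of $\cX$ into the ball of radius $\frac12$, with Lipschitz constant at most $\frac12$. It has a unique fixed point there, which is a smooth function of $d$ by the implicit function theorem. At the fixed point $\rho\in CH^{-1/2}$, so $\phi\in CH^{3/2}$, and
\begin{equation}\label{Smooth}
  d\longmapsto\bigl((A,\widetilde E,Q,\Gamma),\phi,J\bigr)\in C\cD\times CH^{3/2}\times L^2\cY\quad\text{is smooth.}
\end{equation}

\subsection{Propagation of the constraints}\label{E3}

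Now let $d$ come from data and a source as in Theorem \ref{Main}, and let $\rho^0$ be the charge density of the initial state. Consider the closed affine subspace
$$
  \cX_0=\Bigl\{(\rho,J)\in\cX\colon\rho(t)=\rho^0-\int_0^t\dv J\,ds\Bigr\}.
$$
It contains $(\rho^0,0)$, which lies in the unit ball if $T(r,g)$ is small enough. We claim that $\Phi(d,\cdot)$ preserves $\cX_0$.

Let $u\in\cX_0$. Then $\dv E=g(\rho+\rho_\ext)$, so $\widetilde E=E$. Adding \eqref{Homol} and \eqref{Zeq} gives $\cL Q=P_A'[E]$. By \eqref{Cov}, the operator $\gamma=P_A+Q$ then solves $\cL\gamma=0$, which is \eqref{Dirac}. By \eqref{Duhamel}, $\gamma=U\gamma^0U^*$ and $\Gamma=U\Gamma^0U^*$. Hence $0\le\gamma\le1$ and $\Gamma=\gamma-\gamma^2$, so \eqref{Even} holds. Consequently $(\rho^\sharp,J^\sharp)$ is the renormalized charge and current \eqref{Ren} of $\gamma$, and $\rho^\sharp(0)=\rho^0$.

To see that this current is conserved, let $a\in\mathcal S$. We have the exact identity $i[H_0,a_\eps]=\sigma\cdot(\nabla a)_\eps$. Since $a_\eps$ has a Schwartz kernel, $\Tr([H_A,a_\eps]P_A)=0$ and $\Tr[\phi,a_\eps]=0$. Therefore
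$$
  \frac{d}{dt}\Tr(a_\eps\gamma)=\Tr\bigl(\sigma\cdot(\nabla a)_\eps Q\bigr)-i\Tr\bigl([\sA,a_\eps]Q\bigr)+i\Tr\bigl([\phi,a_\eps](\gamma-\tfrac12)\bigr).
$$
The last term involves only the partial trace of $\gamma-\frac12$, which is Hilbert-Schmidt by Theorem \ref{Vac}(3), with norm bounded in $t$. By Lemma \ref{A:Lemma2}, the last two terms tend to zero in $L^1_t$. In the limit we obtain $\partial_t\rho^\sharp+\dv j[Q]=0$. Since $\dv J_\vac=0$, the claim follows.

Thus the fixed point lies in $\cX_0$, and it solves \eqref{Dirac}--\eqref{Ren} in the class \eqref{Class} on $[0,T]$. The construction does not involve $\chi$.

Conversely, take any solution in that class. By \eqref{Maxwell}, its $(\rho,J)$ belongs to $\cX_0$. By \eqref{Gauge}, its potentials are those of Step 1. By \eqref{Duhamel}, its $\gamma$ is the one just constructed. So $(\rho,J)$ is a fixed point, and it lies in the unit ball on a short enough interval. This gives uniqueness locally in time, and hence on any interval.

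\subsection{Gauge invariance}

We check the assertion made after \eqref{Ren}. Let $\zeta\in C_c^\infty(\R^{1+2})$ be real, and replace $(A,\gamma)$ by $(A+\nabla\zeta,e^{i\zeta}\gamma e^{-i\zeta})$. By Theorem \ref{Vac}(4), $\cE_\vac$ and hence $J_\vac$ are unchanged. The Hilbert-Schmidt operators $Q$ and $\tr(\gamma-\frac12)$ are conjugated by $e^{i\zeta}$. This does not affect the limits of their densities, because
$$
  e^{-i\zeta}a_\eps e^{i\zeta}-a_\eps=e^{-i\zeta}[a_\eps,e^{i\zeta}-1]
$$
tends weakly to zero in $\Sch_2$, by Lemma \ref{A:Lemma2}.

\section{Proof of global existence and regularity}\label{F}

We claim that the local solution satisfies
\begin{equation}\label{Work}
  \cE_\kin(t)-\cE_\kin(0)=\int_0^t\!\!\int E\cdot j[Q]\,dx\,ds.
\end{equation}
The right side makes sense: $E^\df\in CL^2$, and $E^\cf\in CH^{1/2}$ by the Gauss law, so $E$ is continuous with values in the dual of $\cY$. We postpone the proof of \eqref{Work} and first draw the conclusions.

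\subsection{Proof of Theorems \ref{Main} and \ref{Reg}}

Since $A\in CH^1\cap C^1L^2$ and $J_\vac\colon H^1\to L^2$ is continuous and divergence-free, Theorem \ref{Vac}(4) gives
$$
  \frac d{dt}\cE_\vac(A)=-\int J_\vac\cdot\partial_tA\,dx=\int E\cdot J_\vac\,dx.
$$
Maxwell's equations, used for each frequency and then integrated, give
$$
  \frac d{dt}\,\frac1{2g}\left(\norm{E}^2+\norm{B}^2\right)=-\int E\cdot(J+J_\ext)\,dx.
$$
Adding these to \eqref{Work} and recalling \eqref{J}, we obtain \eqref{Energy}.

By Theorem \ref{Pos}, all three terms of $\cE$ are nonnegative. Hence
$$
  \cE(t)^{1/2}\le\cE(0)^{1/2}+(g/2)^{1/2}\int_0^t\norm{J_\ext}\,ds,
$$
so $\norm{E}$, $\norm{B}$ and $\cE_\kin$ are bounded on bounded time intervals. In our gauge, $\norm{\partial_tA}\le\norm{E}$ and $\norm{A}_{H^1}\lesssim\norm{A}+\norm{B}$. This bounds $A$ in $H^1$, and \eqref{Kin} then bounds $Q$ and $\Gamma$. The local existence time is therefore bounded below on bounded intervals, and the solution is global. Inequality \eqref{Uniform} follows since $\abs{H_A}\ge1$. On a compact time interval, the solutions near a given one are obtained by composing finitely many of the smooth maps \eqref{Smooth}. This gives the Lipschitz dependence and completes the proof of Theorem \ref{Main}.

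The same composition shows that a $C^k$ family of admissible data and sources produces a $C^k$ family of solutions. The equations commute with translations, so Theorem \ref{Reg}(2) follows by uniqueness.

In case (1), the solution equals the vacuum for $t\le0$. Translate the source by $(s,y)\in(-1,1)\times\R^2$, and solve with vacuum data at time $-1$. This is a smooth family of problems, and its solutions are the translates of the given one. Hence $(s,y)\mapsto(A,E)(t+s,\cdot+y)$ is smooth into $L^2$ for each $t$, which means that $A,E\in C^\infty(\R;H^k)$ for all $k$. The statements about $\phi$, $\rho$ and $J$ follow from \eqref{Gauge} and \eqref{Maxwell}.

\subsection{Proof of \eqref{Work}}

We use the relative trace of Hainzl, Lewin and S\'er\'e \cite{HLSe}. For $X\in\Sch_2$ and an orthogonal projection $P$, with $S=1-2P$, put $\Tr_PX=\frac12\Tr(X+SXS)$ whenever $X+SXS\in\Sch_1$. If $P_1-P_2\in\Sch_2$, then $\Tr_{P_1}$ and $\Tr_{P_2}$ have the same domain and agree there. Indeed,
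$$
  S_2XS_2-S_1XS_1=(S_2-S_1)XS_2+S_1X(S_2-S_1)
$$
is trace class, and its trace is $\Tr(X(S_2^2-S_1^2))=0$.

For $\omega\ge1$ let
$$
  f=\frac{\omega^2H_A}{H_A^2+\omega^2},\qquad k(t)=\Tr_{P_A}(fQ)=\Tr(\abs{f}G),
$$
where we used \eqref{Pauli}. By monotone convergence, $k(t)\to\cE_\kin(t)$ as $\omega\to\infty$. Writing $I_A^\pm=\pm i\omega(H_A\pm i\omega)^{-1}$, we get from \eqref{Cov}
$$
  \cL f=\frac12\sum_\pm I_A^\pm\sE I_A^\pm,
$$
and this is continuous in $t$ with values in $\Sch_2$, by \eqref{R1} and \eqref{R3}. By \eqref{Duhamel}, the increments of $U^*fU$ are thus Lipschitz in $\Sch_2$. Also, $U^*QU$ is continuous in $\Sch_2$.

Let $f_j,P_j,Q_j$ be the values of $U^*fU$, $U^*P_AU$, $U^*QU$ at two times $t_1<t_2$. Since $P_j+Q_j=\gamma^0$, we have $\Delta:=Q_2-Q_1=P_1-P_2\in\Sch_2$. Applying \eqref{Pauli} to the pair of projections $P_1,P_2$, in either order, gives
$$
  \Tr_{P_1}(f_1\Delta)=-\Tr(\abs{f_1}\Delta^2),\qquad\Tr_{P_2}(f_2\Delta)=\Tr(\abs{f_2}\Delta^2).
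$$
It follows that
\begin{gather*}
  k(t_2)-k(t_1)=\Tr\bigl((f_2-f_1)Q_2\bigr)-\Tr(\abs{f_1}\Delta^2),
  \\
  0\le\Tr(\abs{f_1}\Delta^2)\le\Tr\bigl((f_2-f_1)\Delta\bigr)\le C_\omega(t_2-t_1)\norm{\Delta}_2.
\end{gather*}
Summing over a partition of $[0,t]$ and refining it, we conclude that
\begin{equation}\label{kId}
  k(t)-k(0)=\frac12\sum_\pm\int_0^t\Tr\bigl(I_A^\pm\sE I_A^\pm Q\bigr)\,ds.
\end{equation}

It remains to let $\omega\to\infty$ on the right. By \eqref{Diff}, \eqref{R3} and \eqref{R1} with $s=s'=1$,
$$
  \Vert I_A^\pm\sE I_A^\pm-I_0^\pm\sE I_0^\pm\Vert_2\lesssim\norm{A}_{L^\infty}\norm{E}.
$$
This bound is independent of $\omega$ and integrable in time. The difference also tends to zero as a form on $H^1$, because $I_A^\pm\to1$ and $I_0^\pm\to1$ strongly on $H^1$. So it tends weakly to zero in $\Sch_2$ at almost every time, and we may replace $I_A^\pm$ by $I_0^\pm$ in \eqref{kId}. The trace then becomes $\int E\cdot j[I_0^\pm QI_0^\pm]\,dx$.

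The symbols of $I_0^\pm$ are contractions tending to the identity, so $I_0^\pm Q_\ev I_0^\pm\to Q_\ev$ boundedly in $\cT$. For the odd part,
$$
  \frac12\sum_\pm I_0^\pm Q_\od I_0^\pm=m_\omega Q_\od,
  \qquad
  m_\omega=\re\frac{\omega^2}{(\ang{p}+i\omega)(\ang{q}-i\omega)}.
$$
Along any sequence $\omega\to\infty$, this is a cutoff sequence. Since $Q_\od=N+Z_\od$, Theorems \ref{Null} and \ref{Normal} show that $j[m_\omega Q_\od]\to j[N]+j[Z_\od]$ in $L^2\cY$. This proves \eqref{Work}.

\section{Proof of the positivity of the vacuum energy}\label{G}

We prove Theorem \ref{Pos} by treating $x^1$ as an imaginary time variable. We shall use the following lemma, whose proof is given at the end of the section.

\begin{lemma}\label{G:Lemma}
Let $h$ be an invertible Hermitian $n\times n$ matrix, and let $v(s)$ be a continuous, compactly supported function on $\R$ with Hermitian values. Then the Hilbert-Schmidt operator $K=iv(\partial_s+h)^{-1}$ on $L^2(\R;\C^n)$ satisfies $\abs{\Det_2(1+K)}\le1$.
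\end{lemma}

Let $\Pi$ be the negative spectral projection of $h$. The kernel of $(\partial_s+h)^{-1}$ is $e^{-(s-s')h}(1_{s>s'}-\Pi)$. So with $b(s)=(1-\Pi)v(s)\Pi$, the trace of $K^2$ equals
$$
  \tau:=2\iint_{s>s'}\Tr\bigl(b(s)^*e^{-(s-s')\abs{h}}\,b(s')\,e^{-(s-s')\abs{h}}\bigr)\,ds\,ds'.
$$
Now $\Det_4(1+K)\Det_4(1-K)=\Det_2(1+K)\Det_2(1-K)e^{\Tr K^2}$. The lemma, applied to $\pm v$, therefore gives
\begin{equation}\label{Det}
  \abs{\Det_4(1+K)\Det_4(1-K)}\le e^{\re\tau}.
\end{equation}

By Theorem \ref{Vac}(4), $\cE_\vac$ is continuous on $H^1$ and does not change when the gradient of a Schwartz function is added to $A$. If $\widehat A$ is smooth and compactly supported in $\{\xi_2\neq0\}$, then $A_2$ can be removed in this way. Using density twice, we may thus assume that $A=(a,0)$ with $a\in C_c^\infty(\R^2)$. Write
$$
  H_0+i\omega=-i\sigma_1(\partial_1+h),\qquad h=-\omega\sigma_1+\sigma_2-\sigma_3D_2.
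$$
Here $h$ is self-adjoint on $L^2(\R;\C^2)$ and $\abs{h}\ge1$. Conjugation by $\sigma_1$ turns $\sA R_0$ into $K=iv(\partial_s+h)^{-1}\in\Sch_4$, where $s=x^1$ and $v(s)$ is multiplication by $a(s,\cdot)$.

Let $\widetilde a$ be the Fourier transform of $a$ in $x^2$, and set $p=(\omega,p_2)$, $q=(\omega,q_2)$. The symbol of $h$ is conjugate to $\slashed p+\sigma_3$ by a constant unitary or antiunitary map. Hence $\abs{h}$ has the symbol $\ang{p}$, and the kernel of $b(s)$ has squared norm
$$
  \frac1{2\pi}\abs{\widetilde a(s,\xi_2)}^2w_0,\qquad w_0=\abs{\Pi_+(p)\Pi_-(q)}^2=\frac{\xi_2^2}{\Omega^2}\,w_{11}\le\frac{\xi_2^2}{4\ang{p}\ang{q}}.
$$
Here Lemma \ref{Ellipse} is applied with $p-q=(0,\xi_2)$. In particular, $b(s)$ is bounded in $\Sch_2$.

We claim that \eqref{Det} holds for this $K$. Replace $h$ by a step function $h_n$ of $h$, with $\norm{h_n-h}_\infty\le1/n$ and $n\ge2$. This does not change $\Pi$. The operator $h_n$ has an orthonormal basis of eigenvectors, and \eqref{Det} holds after compressing $v$ and $h_n$ to the span of the first $l$ of them. Let $l\to\infty$ and then $n\to\infty$. In both limits $K$ converges in $\Sch_4$, where $\Det_4$ is continuous, and $\tau$ converges by domination. This proves the claim.

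By \eqref{Furry}, the two determinants in \eqref{Det} have the same modulus. Therefore
\begin{equation}\label{Lower}
  \cE_\vac(A)\ge\frac12\int\kappa\,\vert\widehat B\vert^2\,d\xi-\frac1{4\pi}\int\re\tau\,d\omega.
\end{equation}
Convolution with $e^{-\Omega\abs{s}}$ has the multiplier $2\Omega/(\Omega^2+\xi_1^2)$, and $d\omega\,dp_2=dp$. Hence
$$
  \int\re\tau\,d\omega=\frac1{2\pi}\int\abs{\widehat a(\xi_1,\xi_2)}^2\int\frac{2\Omega\,w_0}{\Omega^2+\xi_1^2}\,dp\,d\xi_1\,d\xi_2.
$$
Since $\Omega^2=M^2+\xi_2^2$, Lemma \ref{Ellipse} shows that the inner integral equals
$$
  \frac\pi2\,\xi_2^2\int_2^\infty\frac{1+4M^{-2}}{M^2+\xi_1^2+\xi_2^2}\,dM=4\pi^2\xi_2^2\,\kappa(\xi_1,\xi_2).
$$
As $\vert\widehat B\vert=\abs{\xi_2\widehat a}$, the right side of \eqref{Lower} is exactly zero. Theorem \ref{Pos} follows.

\subsection{Proof of Lemma \ref{G:Lemma}}

Assume that $v$ is supported in $[0,\ell]$. Let $Y(s)$ solve $Y'=-(h+izv)Y$ with $Y(0)=1$, and let $W(z)$ be the restriction of $\Pi Y(\ell)$ to the range of $\Pi$. We claim that
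\begin{equation}\label{JP}
  \Det_2(1+zK)=\det W(z)\,\exp\Bigl(\ell\tr(h\Pi)+iz\int\tr(v\Pi)\,ds\Bigr).
\end{equation}
This is a formula of Jost-Pais type; compare \cite{GM}. Both sides are entire and equal $1$ at $z=0$, so it is enough to compare their logarithmic derivatives for small $z$.

Put $\Xi=W^{-1}\Pi Y(\ell)$. This is the projection onto the range of $\Pi$ along the kernel of $\Pi Y(\ell)$. These two spaces consist of the initial values of the solutions which decay at $-\infty$ and at $+\infty$, respectively. So on $[0,\ell]^2$ the kernel of $(\partial_s+h+izv)^{-1}$ is
$$
  g_z(s,s')=Y(s)(1_{s>s'}-\Xi)Y(s')^{-1}.
$$
The logarithmic derivative of the left side of \eqref{JP} is $\Tr(K(1+zK)^{-1}-K)$. By the resolvent identity, the operator here is a product of two Hilbert-Schmidt operators, and its trace is the integral over the diagonal of its continuous kernel $iv(g_z-g_0)$. This gives
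$$
  i\int\tr\bigl(v(\Pi-Y\Xi Y^{-1})\bigr)\,ds.
$$
On the other hand, $\partial_zY(\ell)=-iY(\ell)\int Y^{-1}vY\,ds$, so $\partial_z\log\det W=-i\int\tr(vY\Xi Y^{-1})\,ds$. This proves \eqref{JP}.

Now take $z=1$, and let $r$ be the rank of $\Pi$. The exterior power $\wedge^rY$ solves a linear equation with coefficient $-(h^{(r)}+iv^{(r)})$, where $h^{(r)}$ and $v^{(r)}$ are the Hermitian operators induced by $h$ and $v$ acting as derivations. The lowest eigenvalue of $h^{(r)}$ is $\tr(h\Pi)$. Hence
$$
  \abs{\det W(1)}\le\norm{\wedge^rY(\ell)}_\infty\le e^{-\ell\tr(h\Pi)},
$$
and the lemma follows from \eqref{JP}.

\section{Proof of the formulas on the ellipses}\label{H}

It remains to prove Lemma \ref{Ellipse}. A rotation of the frame preserves the algebra of the Pauli matrices, so we may take $\xi=(\lambda,0)$ with $\lambda>0$. For $M>2$ let $\Omega=(M^2+\lambda^2)^{1/2}$ and $\beta=(1-4M^{-2})^{1/2}$, and set
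$$
  p=\tfrac12(\lambda+\Omega\beta\cos\theta,\;M\beta\sin\theta),
  \qquad
  q=\tfrac12(-\lambda+\Omega\beta\cos\theta,\;M\beta\sin\theta).
$$
Both $\Omega\beta$ and $M\beta$ increase strictly from $0$ to $\infty$, so these ellipses foliate $\{p\neq\xi/2\}$. Squaring shows that
$$
  2\ang{p}=\Omega+\lambda\beta\cos\theta,\qquad2\ang{q}=\Omega-\lambda\beta\cos\theta.
$$
Thus $\Omega$ and $M$ have their earlier meanings. Also $\abs{p+q}^2=M^2-4+\lambda^2\beta^2\cos^2\theta$, which gives the stated inequalities. The Jacobian is
$$
  \frac14\Bigl(M\beta\,\partial_M(\Omega\beta)\cos^2\theta+\Omega\beta\,\partial_M(M\beta)\sin^2\theta\Bigr)
  =\frac{\Omega^2-\lambda^2\beta^2\cos^2\theta}{4\Omega}=\frac{\ang{p}\ang{q}}{\Omega}.
$$

The trace identities for the Pauli matrices, together with $M^2=2(1+\ang{p}\ang{q}+p\cdot q)$, give
$$
  4\ang{p}\ang{q}\,w_{kl}^\pm=M^2\delta_{kl}-2(p_kq_l+p_lq_k)\mp2i\Omega\,\epsilon_{kl},
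$$
where $\epsilon_{kl}$ is antisymmetric and $\epsilon_{12}=1$. Substituting $p$ and $q$ yields the three formulas for $w^\pm_{kl}\,dp$. Finally, $\lambda\sigma_1=(\slashed p+\sigma_3)-(\slashed q+\sigma_3)$. Multiplying by $\Pi_\mp(q)$ on the left and by $\Pi_\pm(p)$ on the right, we obtain \eqref{Ward}.

\end{document}
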